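\documentclass{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{conjG}{Conjecture G}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{chunk}[equation]{}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\hh}{\mathrm{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\std}{\mathrm{std}}
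\newcommand{\new}{\mathrm{new}}
\newcommand{\mco}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}

\begin{document}

\title[Jacquet--Langlands and integral Hecke algebras]{The Jacquet--Langlands correspondence does not preserve integral Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The torsion Jacquet--Langlands correspondence predicts that the integral Hecke algebra of a quaternion algebra is the new quotient of that of $\GL_2$. Iyengar, Khare and Manning proved a theorem of this kind in weight one over $\QQ$. We show, unconditionally, that the prediction is false in parallel weight one over every other totally real field. Assuming the standard conjecture on Galois representations attached to torsion classes, we show that it is also false for arithmetic hyperbolic three-manifolds over every imaginary quadratic field, and that integral $R=\TT$ fails for inner forms of $\PGL_2$. The discrepancy can have arbitrarily large exponent.

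The cause is local. The Steinberg condition at a prime is the vanishing of the Fitting ideal of a module of Galois coinvariants, whereas quaternionic forms are killed by the annihilator of that module. For three-manifolds, under the same conjecture, we identify the homology itself with a tensor product of such coinvariants.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the Jacquet--Langlands correspondence in situations of positive defect, where cohomology has torsion and a Hecke algebra is not determined by its generic fibre. The expectation has been that the correspondence identifies integral Hecke algebras, torsion included. Our main result is that it does not. We also find the invariant of a Galois representation that controls the quaternionic side.

Fix a prime $\ell\ge5$. Let $F$ be a number field, $D$ a quaternion algebra over $F$ of discriminant $\fd$, and $\fn$ a level prime to $\fd$. Let $\HH$ be the abstract $\ZZ_\ell$-algebra on the Hecke operators $T_v$ and $S_v^{\pm1}$, for $v$ outside a finite set $S$ that contains the primes dividing $\ell\fd\fn$. Write $\TT^D$ for the quotient of $\HH$ that acts faithfully on the homology attached to $D$ at level $\fn$. Write $\TT^{\new}$ for the quotient that acts faithfully on the $\fd$-new part of the homology attached to $\GL_2$ at level $\fd\fn$. As in \cite[\S1.1]{CV}, the new part is the quotient by the classes pulled back from the levels $\fd\fn/v$, for $v\mid\fd$. The statement at issue is
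\begin{equation}\tag{JL}\label{JL}
\TT^D=\TT^{\new}\quad\text{as quotients of $\HH$, at every non-Eisenstein maximal ideal.}
\end{equation}
Enlarging $S$ only weakens \eqref{JL}, and we take $S$ as large as is convenient.

When both sides are torsion-free, \eqref{JL} is the theorem of Jacquet and Langlands. In general it is what one expects if both algebras are Galois deformation rings. Calegari and Venkatesh \cite[\S2.2]{CV} formulated integral $R=\TT$ and Jacquet--Langlands conjectures of this kind for inner forms of $\GL_2$, and supported them by comparing the orders of torsion homology groups. Iyengar, Khare and Manning \cite[\S14]{IKM} used their numerical criterion in higher codimension to prove an isomorphism of this kind for weight one forms on Shimura curves over $\QQ$. They assume that no prime dividing $\fd$ is $1$ modulo $\ell$. A more general version, joint with Diamond, is sketched in \cite{IKM2}.

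\subsection*{Coinvariants at trivial primes}
Write $q_v$ for the norm of a prime $v$, $G_v$ for a decomposition group at $v$, and $\ve$ for the $\ell$-adic cyclotomic character. A prime $v$ is \emph{trivial} for a residual representation $\rhobar$ if $q_v\equiv1\pmod\ell$ and $\rhobar(G_v)=1$. Let $r\colon G_v\to\GL_2(A)$ be a lift of $\rhobar|_{G_v}$ with unramified determinant. There is a unique unramified character $\chi_r\equiv1$ with $\chi_r^2\ve=\det r$, and we set
\[
C(r)=A^2\Big/\sum_{\sigma\in G_v}\bigl(r(\sigma)-\chi_r(\sigma)\bigr)A^2 .
\]
The lift $r$ is Steinberg, in the usual sense of deformation theory, exactly when the Fitting ideal $\Fitt C(r)$ is zero; see \ref{ch:steinberg}. Since $C(r)$ has two generators,
\[
(\ann C(r))^2\subseteq\Fitt C(r)\subseteq\ann C(r).
\]
We show that the Hecke algebra of $D$ satisfies the stronger condition $\ann C(r)=0$, and we construct deformation rings in which the two ideals are far apart. Level raising on $\GL_2$ sees only the Fitting ideal, and this produces the counterexamples.

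\subsection*{Weight one forms over totally real fields}
Let $F\ne\QQ$ be totally real, with $\ell$ unramified in $F$. Let $D$ be a totally indefinite division algebra, split at $\ell$. Let $M^D(U,\ZZ/\ell^s)$ be the module of Katz forms of parallel weight one and level $U$ on the Shimura variety of $D^\times$, where $U$ is maximal at $\ell\fd$. We work here with forms rather than with their Pontryagin dual, the coherent homology in degree zero. The first result is an integral form of local-global compatibility.

\begin{introthm}\label{th:A}
Let $\fm\subset\HH$ be attached to an absolutely irreducible representation $\rhobar\colon G_F\to\GL_2(\FF_\ell)$, and let $\fq\mid\fd$ be trivial for $\rhobar$. Let $N$ be a nonzero $\HH$-submodule of $M^D(U,\ZZ/\ell^s)_\fm$, and let $\TT(N)$ be the image of $\HH$ in $\End(N)$. There is a representation $r\colon G_F\to\GL_2(\TT(N))$ with $\tr r(\Frob_v)=T_v$ for $v\notin S$, and $C(r|_{G_\fq})$ is a faithful $\TT(N)$-module.
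\end{introthm}

Let $f$ be the base change to $F$ of the weight one form $\eta(z)\eta(23z)$. Let $\fn$ be its conductor and $\lambda\colon\HH\to\ZZ_\ell$ its system of eigenvalues. We use level $U_1(\fn)$ for $D$ and level $U_1(\fn)\cap U_0(\fd)$ for $\GL_2$. Let $M^D$ and $M$ be the corresponding modules of forms with coefficients in $\QQ_\ell/\ZZ_\ell$, and let $\TT$ be the image of $\HH$ in $\End(M)$.

\begin{introthm}\label{th:B}
Let $F\neq\QQ$ be any totally real field. Let $\ell$ be a sufficiently large prime that splits completely in $F(\zeta_3)$, and let $n\ge1$. There are infinitely many discriminants $\fd=\fp\fq$ with the following properties.
\begin{enumerate}[\quad\rm(1)]
\item The map $\lambda\bmod\ell^{2n}$ factors through $\TT^{\new}$.
\item If $\HH$ acts on a submodule $N\subseteq M^D$ through $\TT$, then $\lambda\bmod\ell^{n+1}$ does not factor through $\TT(N)$.
\end{enumerate}
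In particular, \eqref{JL} is false in parallel weight one over $F$.
\end{introthm}

\subsection*{Arithmetic hyperbolic three-manifolds}
Now let $F$ be imaginary quadratic, and let $Y^D(\fn)$ be the compact orbifold attached to $D^\times/F^\times$ and an Eichler order of squarefree level $\fn$. Here we assume Conjecture G of Section \ref{se:betti}. It asserts the existence of Galois representations with the expected local properties, and is the analogue for $D$ of the hypothesis made for $\PGL_2$ in \cite{CG} and \cite[\S13]{IKM}. Let $R^D$ be the deformation ring that goes with $Y^D(\fn)$, and $r$ its universal representation.

\begin{introthm}\label{th:C}
Assume Conjecture G. Let $\rhobar$ and $\fm$ be as in \ref{ch:betti}, and let $\Sigma$ be the set of primes dividing $\fd$ that are trivial for $\rhobar$. If $\hh_1(Y^D(\fn),\mco)_\fm$ has positive rank, there is an isomorphism of $R^D$-modules
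\[
\hh_1(Y^D(\fn),\mco)_\fm\cong\bigotimes_{v\in\Sigma}C(r|_{G_v}),
\]
the tensor product being taken over $R^D$. Thus the kernel of $R^D\twoheadrightarrow\TT^D_\fm$ is the annihilator of this tensor product.
\end{introthm}

Let $E/\QQ$ be a semistable elliptic curve whose conductor is not prime. Let $\fp$ be a prime of $F$ of bad reduction, let $\fp\fn$ be the conductor of $E_F$, and let $\lambda\colon\HH\to\ZZ_\ell$ be the system of eigenvalues of $E_F$.

\begin{introthm}\label{th:D}
Assume Conjecture G for the imaginary quadratic field $F$. Let $\ell$ be a sufficiently large prime that splits in $F$, and let $n\ge1$. There are infinitely many primes $\fq$ such that, for $\fd=\fp\fq$, the following hold.
\begin{enumerate}[\quad\rm(1)]
\item The map $\lambda\bmod\ell^{2n}$ factors through $\TT^{\new}$, and $E[\ell^{2n}]$ is a point of $R^D$.
\item The map $\lambda\bmod\ell^{n}$ factors through $\TT^D$, but $\lambda\bmod\ell^{n+1}$ does not.
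\end{enumerate}
In particular, \eqref{JL} is false over $F$, and $R^D\to\TT^D_\fm$ is not injective.
\end{introthm}

An integral $R=\TT$ statement for inner forms that covers Taylor--Wiles levels contains Conjecture G. Theorem \ref{th:D} therefore refutes that statement without any hypothesis.

\subsection*{Scope of the results}
The failure of \eqref{JL} for three-manifolds is proved only under Conjecture G. Theorems \ref{th:A} and \ref{th:B} are unconditional. They concern the classical Hecke algebra acting on Katz forms, and not the action on higher coherent cohomology. All the examples use a trivial prime. They do not conflict with a correspondence between maximal ideals, or with the numerical results of \cite{CV}.

\subsection*{Earlier work}
Ribet \cite{Ri2} discovered that a scalar Frobenius at a prime of the discriminant causes multiplicity two on Shimura curves, and Helm \cite{He} developed this further. The link between definite quaternionic forms and the bad reduction of Shimura curves, used in Proposition \ref{pr:definite}, is the one behind their work. The passage from Katz forms to definite quaternionic forms is a version with jets of Serre's restriction to the supersingular locus \cite{Se}.

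Manning \cite{Ma} showed that a patched module at trivial primes is determined by its self-duality. Iyengar, Khare and Manning \cite[\S11]{IKM} proved that patching preserves duality in positive defect. They observed, as did Calegari, that Manning's multiplicity formula then carries over, and they asked what else his method says about the homology. Theorem \ref{th:C} follows their strategy. What it adds is the identification of the module with Galois coinvariants, which lets us compute its annihilator.

The auxiliary primes are chosen in the manner of Ramakrishna \cite{Ra}. The idea that a condition on tangent spaces can force all deformations over a quadratic field to come from $\QQ$ appears in the work of Calegari and Mazur \cite{CM}. Buchsbaum and Eisenbud \cite{BE} proved that the annihilator and the Fitting ideal agree when the latter has the largest possible grade. This explains why the two ideals agree for the universal local lift and separate only after passing to a global deformation ring.

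\part{Commutative algebra of coinvariants}

In this part $\mco$ is the ring of integers of a finite extension of $\QQ_\ell$, with uniformizer $\varpi$ and residue field $k$. Coefficient rings are complete noetherian local $\mco$-algebras with residue field $k$. Frobenius elements are arithmetic.

\section{Annihilators and Fitting ideals}

Fix a prime $v$ with $q_v\equiv1\pmod\ell$, with inertia group $I_v$. Let $r\colon G_v\to\GL_2(A)$ be a continuous lift of the trivial representation, with unramified determinant, and put $\chi=\chi_r$. The formation of $C(r)$ and of its Fitting ideal commutes with change of coefficients. The formation of its annihilator does not.

The first lemma is the source of the relations satisfied by quaternionic forms.

\begin{lemma}\label{le:kill}
Let $x$ be an element of a left $\mathrm M_2(A)$-module such that $r(\sigma)x=\chi\ve(\sigma)x$ for all $\sigma\in G_v$. If an ideal $\fa\subseteq A$ kills $x$, then so does $\ann_A\bigl(C(r)/\fa C(r)\bigr)$.
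\end{lemma}

\begin{proof}
Let $g$ be in this annihilator. Applying the definition to both columns of the scalar matrix $g$ gives
\[
g=\sum_i\bigl(r(\sigma_i)-\chi(\sigma_i)\bigr)X_i+Y,\qquad X_i\in\mathrm M_2(A),\quad Y\in\mathrm M_2(\fa).
\]
The adjugate is an $A$-linear anti-automorphism of $\mathrm M_2(A)$. It fixes $g$, and since $\det r=\chi^2\ve$ it sends $r(\sigma)-\chi(\sigma)$ to
\[
-\chi(\sigma)\,r(\sigma)^{-1}\bigl(r(\sigma)-\chi\ve(\sigma)\bigr).
\]
So $g$ lies in the left ideal generated by $\fa$ and the elements $r(\sigma)-\chi\ve(\sigma)$. This ideal kills $x$.
\end{proof}

The next result shows that an extra symmetry makes the annihilator as large as it can be at an augmentation.

\begin{proposition}\label{pr:gap}
Let $\lambda\colon A\to\mco$ be a map of $\mco$-algebras, $\vf\in G_v$ a lift of Frobenius, and $n\ge1$. Assume the following.
\begin{enumerate}[\quad\rm(a)]
\item The kernel of $\lambda$ is generated by the entries of $r(\sigma)-1$, for $\sigma\in I_v$.
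\item There are an automorphism $\theta$ of $G_v$ that fixes $\vf$ and $\chi$, and a matrix $\Phi\in\GL_2(A)$ whose reduction has distinct eigenvalues in $k$, such that $r(\theta\sigma)=\Phi r(\sigma)\Phi^{-1}$ for all $\sigma$.
\item Both eigenvalues of $\lambda\bigl(r(\vf)-\chi(\vf)\bigr)$ have valuation $n$.
\end{enumerate}
Then $\lambda(\Fitt C(r))=(\varpi^{2n})$ and $\lambda(\ann C(r))=(\varpi^n)$.
\end{proposition}

\begin{proof}
By Hensel's lemma there is a basis $e_1,e_2$ of $A^2$ in which $\Phi$ is diagonal. The difference of its diagonal entries is a unit. As $r(\vf)$ commutes with $\Phi$, we have $r(\vf)-\chi(\vf)=\mathrm{diag}(a_1,a_2)$. By (a) and (c),
\[
C(r)\otimes_{A,\lambda}\mco\cong(\mco/\varpi^n)^2 .
\]
This gives the claim about the Fitting ideal, and the inclusion $\lambda(\ann C(r))\subseteq(\varpi^n)$.

By (b), the kernel of $A^2\to C(r)$ is stable under $\Phi$. Hence it equals $J_1e_1\oplus J_2e_2$ for ideals $J_1,J_2$, and $\ann C(r)=J_1\cap J_2$. Let $K_i$ be the ideal generated by the $i$th rows of the matrices $r(\sigma)-1$, for $\sigma\in I_v$. Then $J_i$ contains $a_i$ and $K_i$, and $K_1+K_2=\ker\lambda$ by (a). By (c) we can write
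\[
u_ia_i=\varpi^n+x_{i1}+x_{i2},\qquad u_i\in\mco^\times,\quad x_{ij}\in K_j .
\]
Put $g=\varpi^n+x_{12}+x_{21}$. Then $g\equiv u_ia_i\pmod{K_i}$ for $i=1,2$. So $g\in J_1\cap J_2$, and $\lambda(g)=\varpi^n$.
\end{proof}

\section{Self-dual modules over Steinberg rings}

This section is needed only for Theorems \ref{th:C} and \ref{th:D}. Here all lifts have determinant $\ve$, so $\chi_r=1$.

\begin{chunk}\label{ch:steinberg}
Let $q=q_v\equiv1\pmod\ell$. Let $A_v$ be the quotient of the universal lifting ring of the trivial representation by $\Fitt C(r)$, and let $r_v$ be the universal lift over $A_v$.

A lift is tamely ramified. So it is given by the images $1+P$ of Frobenius and $1+N$ of a generator of tame inertia, and $C(r)$ is the cokernel of the $2\times4$ matrix $(P\,|\,N)$. If the $2\times2$ minors of this matrix vanish, the condition $\det r=\ve$ says that $\tr P=q-1$ and $\tr N=0$. The entries of $\mathrm{adj}(P)N$, $\mathrm{adj}(N)P$ and $\mathrm{adj}(N)N$ lie in the ideal of minors, so these conditions give
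\[
PN=(q-1)N,\qquad NP=0,\qquad N^2=0 .
\]
The tame relation $(1+P)(1+N)=(1+N)^q(1+P)$ follows from these. Hence $A_v$ is the completion at the origin of
\[
A_v^\circ=\mco[P,N]\big/\bigl(\tr P-q+1,\ \tr N,\ 2\times2\text{ minors of }(P\,|\,N)\bigr).
\]
We see below that $A_v$ is a domain, flat over $\mco$. Its points in characteristic zero are the extensions of $1$ by $\ve$. So it is the Steinberg lifting ring of \cite{Sh,Ma}.
\end{chunk}

Let $\Sigma$ be a finite set of such primes, let $g\ge0$, and set
\[
R_\infty=\Bigl(\widehat{\bigotimes}_{v\in\Sigma}A_v\Bigr)[\![x_1,\dots,x_g]\!],\qquad
C_\infty=\bigotimes_{v\in\Sigma}\bigl(C(r_v)\otimes_{A_v}R_\infty\bigr).
\]
A maximal Cohen--Macaulay $R_\infty$-module $M$ is \emph{self-dual} if $M\cong\Hom(M,\omega)$, where $\omega$ is the canonical module. The following is an explicit form of \cite[Theorem 3.1]{Ma}.

\begin{proposition}\label{pr:unique}
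The ring $R_\infty$ is a Cohen--Macaulay normal domain, flat over $\mco$ of relative dimension $3|\Sigma|+g$. The module $C_\infty$ is a self-dual maximal Cohen--Macaulay module of rank one, and up to isomorphism it is the only one.
\end{proposition}

\begin{proof}
Let $X_v\subset\mathbb P^1\times\Spec A_v^\circ$ be the scheme of triples $(L,P,N)$ such that the line $L$ contains the images of $P$ and $N$. In a basis whose first vector spans $L$,
\[
P=\begin{pmatrix}q-1&*\\0&0\end{pmatrix},\qquad N=\begin{pmatrix}0&*\\0&0\end{pmatrix}.
\]
So $X_v$ is an $\mathbb A^2$-bundle over $\mathbb P^1_\mco$. The map $X_v\to\Spec A_v^\circ$ is projective, and it is an isomorphism wherever some entry of $(P\,|\,N)$ is invertible. The remaining locus is the origin in the special fibre, over which the fibre is $\mathbb P^1_k$.

Thus $\Spec A_v^\circ$ is irreducible of dimension $4$, and the minors generate an ideal of grade $3$ in a polynomial ring over $\mco$ in six variables. This is the largest possible grade. So the Eagon--Northcott and Buchsbaum--Rim complexes are free resolutions of length $3$ of $A_v^\circ$ and of the cokernel of $(P\,|\,N)$. For a $2\times4$ matrix the second complex is self-dual. For these facts see \cite[\S A2.6]{Ei}. Both modules are therefore Cohen--Macaulay, and so flat over $\mco$. Tensor these resolutions over $\mco$ and complete. It follows that $R_\infty$ is Cohen--Macaulay and flat of the stated dimension, and that $C_\infty$ is maximal Cohen--Macaulay and self-dual. It has rank one because each $(P\,|\,N)$ generically has rank one.

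Let $X$ be the base change of $\prod_vX_v\times\mathbb A^g$ to $\Spec R_\infty$. It is regular, since the completion map of an excellent local ring is regular. The map $X\to\Spec R_\infty$ is an isomorphism outside closed subsets of codimension at least $3$ on both sides. Hence $R_\infty$ is normal, and its divisor class group is $\Pic X$.

A maximal Cohen--Macaulay module $M$ of rank one is reflexive, and if it is self-dual then $2[M]=[\omega]$ in the class group. It remains to see that $\Pic X$ has no $2$-torsion. The closed fibre of $X$ is $(\mathbb P^1_k)^\Sigma$, so proper base change gives
\[
\hh^1(X,\mu_2)=\hh^1\bigl((\mathbb P^1_k)^\Sigma,\mu_2\bigr)=k^\times/k^{\times2}.
\]
All these classes come from units of $R_\infty$. The Kummer sequence now gives $(\Pic X)[2]=0$.
\end{proof}

\part{Deformation rings and Hecke algebras}

We treat two cases in parallel. In each there is a representation $\rho\colon G_\QQ\to\GL_2(\ZZ_\ell)$ and a finite set $S_0$ of primes of $F$.

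\smallskip\noindent\textbf{Case (Wt1).} The field $F$ is totally real of degree $d\ge2$. Let $L_0$ be the splitting field of $x^3-x-1$, and let $\rho$ be the irreducible two-dimensional representation of $\Gal(L_0/\QQ)=S_3$. It is attached to $\eta(z)\eta(23z)$. The only totally real subfield of $L_0$ is $\QQ$, so $\Gal(FL_0/F)=S_3$. The set $S_0$ consists of the primes dividing $23\,\mathrm{disc}(F)$.

\smallskip\noindent\textbf{Case (PGL2).} The field $F$ is imaginary quadratic, and $\rho$ is the Tate module of $E$. The set $S_0$ consists of the primes dividing $\mathrm{disc}(F)$ or the conductor of $E$.

\section{Galois deformation theory}\label{se:galois}

\begin{chunk}\label{ch:ell}
Let $W=\mathrm{ad}^0\rhobar$. In Case (Wt1) we have $W=\sgn\oplus\std$, where $\sgn=\det\rhobar$ and $\std\cong\rhobar$.

Let $\Sigma$ be a finite set of primes of $F$ that are outside $S_0$ and prime to $\ell$. Let $R_\Sigma$ classify the deformations of $\rhobar|_{G_F}$ that have determinant $\det\rho$, are unramified outside $S_0\cup\Sigma\cup\{v\mid\ell\}$, and at $v\mid\ell$ are unramified in Case (Wt1) and finite flat in Case (PGL2). Its tangent space is a Selmer group, written $\hh^1_\Sigma(F,W)$. The representation $\rho$ gives an augmentation $\lambda\colon R_\Sigma\to\ZZ_\ell$. We impose three conditions on $\ell$.
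\begin{enumerate}[\quad(L1)]
\item The prime $\ell\ge7$ splits completely in $F$ and is prime to $S_0$. In Case (Wt1), $\ell\equiv1\pmod3$. In Case (PGL2), $\rho$ is surjective and $\rhobar|_{G_F}$ is ramified at all primes of bad reduction.
\item $\hh^0(F_v,W(1))=0$ for all $v\in S_0$.
\item $\hh^1_\varnothing(F,W)=0$.
\end{enumerate}

Among the primes with the splitting behaviour required in (L1), conditions (L1) and (L2) exclude only finitely many. For (L1) use Serre's open image theorem and the Tate curve. For (L2), it suffices in Case (Wt1) that $q_v^6\not\equiv1\pmod\ell$. At a prime of multiplicative reduction it suffices that $q_v^2\not\equiv1\pmod\ell$. At a prime of good reduction, the determinant of $1-\Frob_v$ on $\mathrm{ad}^0\rho(1)$ is a nonzero integer independent of $\ell$.

For $v\nmid\ell$ the quotient of $\hh^1(F_v,W)$ by its unramified subgroup is dual to $\hh^1_{\mathrm{ur}}(F_v,W(1))$, so it has dimension $\dim\hh^0(F_v,W(1))$. Under (L2), all classes are therefore unramified at $S_0$. In Case (Wt1) it follows that (L3) holds when $\ell$ does not divide the class number of $FL_0$. In Case (PGL2) we verify (L3) in Lemma \ref{le:L3}.
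\end{chunk}

The aim of this section is the following result.

\begin{proposition}\label{pr:primes}
Assume {\rm(L1)--(L3)} and let $n\ge1$. There are infinitely many trivial primes $\fq$ for $\rhobar$ with the following properties, where $\Sigma=\{\fq\}$ in Case {\rm(PGL2)}, and $\Sigma=\{\fp,\fq\}$ for a suitable prime $\fp$ in Case {\rm(Wt1)}.
\begin{enumerate}[\quad\rm(1)]
\item If $r$ is the universal representation over $R_\Sigma$, then
\[
\lambda\bigl(\Fitt C(r|_{G_\fq})\bigr)=(\ell^{2n})\quad\text{and}\quad\lambda\bigl(\ann C(r|_{G_\fq})\bigr)=(\ell^n).
\]
\item For $v\in\Sigma$ the number $1+q_v$ is prime to $\ell$, and the eigenvalues $\alpha,\beta$ of $\rho(\Frob_v)$ satisfy $(\alpha-q_v\beta)(\beta-q_v\alpha)\equiv0\pmod{\ell^{2n}}$.
\end{enumerate}
\end{proposition}

Positive defect enters through the fact that the dual Selmer group is larger than the Selmer group. By the next lemma, this lets us allow ramification at a new prime without creating new tangent vectors.

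\begin{lemma}\label{le:cheb}
Let $K$ be a number field, $V$ an absolutely irreducible $\FF_\ell[G_K]$-module with a Selmer structure $\mathcal L$, and $V'=\Hom(V,\mu_\ell)$. Let $L/K$ be a finite Galois extension that splits $V$ and $V'$. Assume that some central element of $\Gal(L/K)$ acts on $V'$ by a scalar other than $1$. Let $\sigma\in\Gal(L/K)$ satisfy
\[
\dim (V')^\sigma\le\dim\hh^1_{\mathcal L^\perp}(K,V').
\]
Then there are infinitely many primes $v$ with Frobenius $\sigma$ in $L$ such that removing the local condition at $v$ does not enlarge $\hh^1_{\mathcal L}(K,V)$.
\end{lemma}

\begin{proof}
Put $e=\dim(V')^\sigma$, and choose cocycles $\kappa_1,\dots,\kappa_e$ whose classes in the dual Selmer group are independent. The central element shows that $\hh^1(L/K,V')=0$, so the $\kappa_i$ remain independent on $G_L$. As $V'$ is absolutely irreducible, they define a surjection $G_L\to(V')^e$. We can therefore lift $\sigma$ to $\tilde\sigma\in G_K$ so that the $\kappa_i(\tilde\sigma)$ form a basis of $V'/(\sigma-1)V'$.

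Choose $v$, outside the support of $\mathcal L$, whose Frobenius agrees with $\tilde\sigma$ on the extension of $L$ cut out by the $\kappa_i$. The dual Selmer group then maps onto $\hh^1_{\mathrm{ur}}(K_v,V')$. By global reciprocity, a class that satisfies $\mathcal L$ away from $v$ is orthogonal at $v$ to this group. So it is unramified at $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:primes}]
Let $L$ be the extension of $F(\zeta_{\ell^{2n}})$ cut out by $\rho\bmod\ell^{2n}$. In Case (Wt1),
\[
\Gal(L/F)=S_3\times(\ZZ/\ell^{2n})^\times,
\]
and in Case (PGL2), $\Gal(L/F)=\GL_2(\ZZ/\ell^{2n})$. When $F$ is quadratic, $\Gal(L/\QQ)$ is the product of this group with $\Gal(F/\QQ)$. The central subgroup $(\ZZ/\ell^{2n})^\times$ supplies the element required by Lemma \ref{le:cheb} in each application below. In Case (Wt1), let $c\in S_3$ be a $3$-cycle and $\zeta\in\ZZ_\ell$ a primitive cube root of unity.

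We shall arrange that $\hh^1_{\Sigma\smallsetminus\{\fq\}}(F,W)=0$. Then $R_{\Sigma\smallsetminus\{\fq\}}=\ZZ_\ell$, which is condition (a) of Proposition \ref{pr:gap} for $r|_{G_\fq}$. For condition (b) we use the following remark. An involution of $R_\Sigma$ that is trivial on the tangent space is the identity. Indeed, as $\ell$ is odd, the invariant subring then maps onto the relative cotangent space.

\smallskip
\emph{Case {\rm(Wt1)} with $d\ge3$.} Apply the Greenberg--Wiles formula \cite[\S2.3]{DDT} to $\std$. The finite places contribute $0$, by (L2), and each real place contributes $-1$. By (L3) the dual Selmer group of $\std$ has dimension $d$.

The element $(c,\zeta)$ has a one-dimensional fixed space on $\std(1)$ and fixes no nonzero vector of $\sgn(1)$. Lemma \ref{le:cheb} gives a prime $\fp$ with this Frobenius and with $\hh^1_{\{\fp\}}(F,W)=0$. It satisfies (2), since $\alpha/\beta=\zeta^{\pm1}$ and $q_\fp\equiv\zeta\pmod{\ell^{2n}}$.

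After the condition at $\fp$ is removed, the dual Selmer group of $\std$ has dimension $d-1\ge2$. So the lemma gives primes $\fq$ with Frobenius $(1,1+\ell^n)$ and with $\hh^1_\Sigma(F,\std)=0$.

The matrix $\Phi_0=\rho(c)-\rho(c)^{-1}$ has eigenvalues $\pm(\zeta-\zeta^{-1})$, and it conjugates $\rho$ to $\rho\otimes\det\rho$. The rule $r'\mapsto\Phi_0(r'\otimes\det\rho)\Phi_0^{-1}$ is an involution of the deformation problem. It acts by $+1$ on $\hh^1_\Sigma(F,\sgn)$ and by $-1$ on $\hh^1_\Sigma(F,\std)=0$, so it is trivial. Hence $r=\Phi(r\otimes\det\rho)\Phi^{-1}$ for some $\Phi$ congruent to $\Phi_0$. Since $\det\rho$ is trivial on $G_\fq$, condition (b) holds with $\theta$ the identity. Finally $\rho(\Frob_\fq)=1$ and $\chi(\Frob_\fq)=q_\fq^{-1/2}$, which gives (c).

\smallskip
\emph{$F$ quadratic, in either case.} Let $\delta$ be the character of $\Gal(F/\QQ)$. If $\Sigma$ consists of inert primes, then $\hh^1_\Sigma(F,W)$ is the direct sum of Selmer groups over $\QQ$ for $W$ and for $W\otimes\delta$. These are the two eigenspaces of $\Gal(F/\QQ)$.

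Put $V=\std$ in Case (Wt1) and $V=W$ in Case (PGL2). For $\Sigma=\varnothing$, the dual Selmer group of $V\otimes\delta$ over $\QQ$ has dimension one. Indeed, in Case (PGL2) the Greenberg--Wiles formula has the terms $+1$ at $\ell$ and $-2$ at infinity. In Case (Wt1) its only nonzero term is $-1$ at infinity, and the same holds there for $V$ itself.

In Case (Wt1), consider the element of $\Gal(L/\QQ)$ that is nontrivial on $F$ and has second component $(c,\zeta)$. Its eigenvalues on $W(1)$ are $1,\zeta^2$ on $\std(1)$ and $\zeta$ on $\sgn(1)$. Its eigenvalues on $W\otimes\delta(1)$ are the negatives of these. Apply Lemma \ref{le:cheb} to $\std$ over $\QQ$. This gives an inert prime $\fp$ with $\hh^1_{\{\fp\}}(F,W)=0$, and removing the condition at $\fp$ does not change the Selmer structure on $W\otimes\delta$. The Frobenius of $\fp$ is $(c^2,\zeta^2)$, so $\fp$ satisfies (2).

In both cases, now let $\sigma\in\Gal(L/\QQ)$ be nontrivial on $F$, with second component
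\[
(\text{a transposition},\,-1-\ell^n)\qquad\text{or}\qquad\mathrm{diag}(1+\ell^n,\,-1-\ell^n)
\]
respectively. As $\delta\ve(\sigma)\equiv1\pmod\ell$, it acts on $W\otimes\delta(1)$ as it does on $W$. Its fixed space is a line contained in $V\otimes\delta(1)$. Lemma \ref{le:cheb}, applied to $V\otimes\delta$, gives rational primes $q$ with Frobenius $\sigma$ such that, for $\fq=q\mco_F$, the group $\Gal(F/\QQ)$ acts trivially on $\hh^1_\Sigma(F,W)$.

Let $\vf_q\in G_{\QQ_q}$ be a lift of Frobenius. The rule
\[
r'\longmapsto\bigl(\tau\mapsto\rho(\vf_q)\,r'(\vf_q^{-1}\tau\vf_q)\,\rho(\vf_q)^{-1}\bigr)
\]
is an involution of the deformation problem. It induces the action of $\Gal(F/\QQ)$ on the tangent space, so it is trivial. Hence $r(\vf_q\tau\vf_q^{-1})=\Phi r(\tau)\Phi^{-1}$ for some lift $\Phi$ of $\rhobar(\vf_q)$, and $\rhobar(\vf_q)$ has eigenvalues $\pm1$. This is condition (b), with $\vf=\vf_q^2$ and with $\theta$ conjugation by $\vf_q$.

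In Case (Wt1) we have $\rho(\vf)=1$ and $\chi(\vf)=-1/q$. In Case (PGL2) we have $\rho(\vf)\equiv(1+\ell^n)^2\pmod{\ell^{2n}}$ and $\chi=1$. In both cases (c) follows.

\smallskip
Proposition \ref{pr:gap} now gives (1) in all cases. At $\fq$ the numbers $\alpha$, $\beta$ and $q_\fq$ are all $1$ modulo $\ell^n$, which gives (2).
\end{proof}

\section{Hecke algebras for weight one forms}\label{se:wt1}

In this section $F\ne\QQ$ is totally real, and $\rhobar$, $\fm$ and $\fq$ are as in Theorem \ref{th:A}. A Galois representation is \emph{attached} to a quotient of $\HH$ if $\Frob_v$ has characteristic polynomial $X^2-T_vX+q_vS_v$ for $v\notin S$. Since $\rhobar$ is absolutely irreducible, a lift of $\rhobar$ is determined up to conjugacy by its traces \cite{Ca3}.

\subsection*{Definite quaternion algebras}
Let $B$ be a totally definite quaternion algebra over $F$, ramified at $\fq$. Let $U\subset B^\times(\A_f)$ be a compact open subgroup that is maximal at $\fq$ and arbitrary at $\ell$. Write $\mathcal S(U,A)$ for the module of $A$-valued functions on the finite set $B^\times\backslash B^\times(\A_f)/U$.

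\begin{proposition}\label{pr:definite}
Let $N$ be a nonzero $\HH$-submodule of a direct sum of copies of $\mathcal S(U,\ZZ/\ell^s)_\fm$. There is a representation $r$ attached to $\TT(N)$, and $C(r|_{G_\fq})$ is a faithful $\TT(N)$-module.
\end{proposition}

\begin{proof}
We may shrink $U$ away from $\fq$. Let $B'$ be the quaternion algebra that is split at $\fq$ and at one real place, and agrees with $B$ elsewhere. Let $Y$ be its Shimura curve of level $U^\fq U_0(\fq)$. It is projective, as $F\ne\QQ$.

We recall the geometry of $Y$ at $\fq$ from \cite{Ca1,Ja}; see also \cite{Ne}. It has a semistable model. The special fibre consists of two copies of the reduction of the curve of level prime to $\fq$, which cross at the supersingular points. These points form the set $B^\times\backslash B^\times(\A_f)/U$, compatibly with Hecke operators away from $\fq$. So the first cohomology of the dual graph, with coefficients in $A$, is the quotient of $\mathcal S(U,A)$ by the functions that factor through the reduced norm. These functions are Eisenstein. For any semistable curve, the cohomology of the dual graph injects into that of the geometric generic fibre, as a Galois submodule on which inertia acts trivially. We thus get compatible Hecke-equivariant injections
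\begin{equation}\label{eq:graph}
\mathcal S(U,A)_\fm\hookrightarrow\hh^1(Y_{\overline F},A)_\fm\qquad\text{for $A=\ZZ_\ell$ and $A=\ZZ/\ell^s$.}
\end{equation}

Put $H=\hh^1(Y_{\overline F},\ZZ_\ell)_\fm$ and $\TT'=\TT(H)$. The module $H$ is torsion-free, and $H/\ell^s$ is the localized cohomology with coefficients in $\ZZ/\ell^s$. By \cite{Ca2,Ca3} there is a representation $r'$ attached to $\TT'$, and $\det r'$ is unramified at $\fq$. By \cite{Ca2}, $H\otimes\overline\QQ_\ell$ is a direct sum of Hecke eigenspaces, each a sum of copies of the corresponding specialization of $r'$. Depending on conventions, one must first twist the Galois action by powers of $\ve$ and $\det r'$. We make this twist, which is unramified at $\fq$. The map $\TT'[G_F]\to\mathrm M_2(\TT')$ given by $r'$ is surjective, because $\rhobar$ is absolutely irreducible. Its kernel kills $H\otimes\QQ_\ell$, and hence $H$. So $H$ is an $\mathrm M_2(\TT')$-module on which $G_F$ acts through $r'$.

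We claim that $G_\fq$ acts on the submodule $\mathcal S(U,\ZZ_\ell)_\fm$ by $\chi_{r'}\ve$. It suffices to check this on each eigenspace over $\overline\QQ_\ell$. The automorphic representation of $\GL_2$ in question is an unramified twist of the Steinberg representation at $\fq$. By \cite{Ca2}, its Galois representation restricted to $G_\fq$ is a ramified extension of an unramified character $\chi'$ by $\chi'\ve$. Since $\rhobar(G_\fq)=1$ we have $\chi'\equiv1$, so $\chi'$ is the specialization of $\chi_{r'}$. The inertia invariants are the line $\chi'\ve$. This proves the claim.

By \eqref{eq:graph}, $N$ lies in a sum of copies of $H/\ell^s$, and $G_\fq$ acts on it by $\chi_{r'}\ve$. Write $\TT(N)=\TT'/\fa$ and let $r=r'\bmod\fa$. By Lemma \ref{le:kill}, the annihilator of $C(r|_{G_\fq})$ kills $N$. So it is zero in $\TT(N)$.
\end{proof}

\subsection*{Katz forms}
\begin{chunk}\label{ch:katz}
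Assume that $\ell$ is unramified in $F$. Let $D$ be a totally indefinite quaternion algebra, split at $\ell$; we allow $D=\mathrm M_2(F)$. Choose a maximal $\ZZ_{(\ell)}$-order $\mco_D$, a positive involution that preserves it, and a rank one idempotent $e\in\mco_D\otimes\ZZ_\ell\cong\mathrm M_2(\mco_F\otimes\ZZ_\ell)$. Identify $D^\times$ with the automorphism group of the left $D$-module $D$.

A \emph{test object} over a $\ZZ_\ell$-algebra is a tuple $(A,\iota,\mu,\xi)$ as in \cite[\S5]{Ko}. Here $A$ is an abelian scheme of dimension $2d$, up to isogeny prime to $\ell$; $\iota$ is an action of $\mco_D$ that satisfies the determinant condition; $\mu$ is a compatible polarization of degree prime to $\ell$; and $\xi$ is a $U^\ell$-orbit of $D$-linear trivializations of the rational Tate module away from $\ell$. Put $\omega_A=\det(e\Lie A)^{-1}$.

An element of $M^D(U,\ZZ/\ell^s)$ is a functorial rule $h(A,\iota,\mu,\xi)\in\omega_A$, on test objects over $\ZZ/\ell^s$-algebras, that is unchanged when $\mu$ is multiplied by a totally positive unit of $\mco_F\otimes\ZZ_{(\ell)}$. For small $U$ this module is $\hh^0(X_U,\omega/\ell^s)$, where $X_U$ is the smooth integral model of the Shimura variety of $D^\times$. The scheme $X_U$ is an \'etale quotient of the moduli scheme of test objects, and it is projective if $D$ is a division algebra.

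The group $D^\times(\A_f^\ell)$ acts through $\xi$. For $D=\mathrm M_2(F)$ we recover Hilbert modular forms by Morita equivalence. We twist the action by the power of $|\nrd|$ that gives the usual operators $T_v$ and $\langle v\rangle=q_vS_v$ in that case, and we use the same twist for every $D$.
\end{chunk}

\begin{lemma}\label{le:jets}
Let $D$ be a division algebra. There are a totally definite quaternion algebra $B$, isomorphic to $D$ at the finite primes not dividing $\ell$, and a compact open subgroup $U'_\ell\subset(B\otimes\QQ_\ell)^\times$, such that $M^D(U,\ZZ/\ell^s)$ embeds as an $\HH$-module in a direct sum of copies of $\mathcal S(U^\ell U'_\ell,\ZZ/\ell^s)$.
\end{lemma}

\begin{proof}
We may assume that $U$ is small. Take a point with complex multiplication by a quadratic extension of $F$ in which the primes dividing $\ell\fd$ are inert. Its reduction is a test object $x=(A_0,\iota,\mu,\xi)$ over $\overline\FF_\ell$ with $A_0$ supersingular. We fix a trivialization $\xi$ in its orbit. The commutant $B$ of $D$ in $\End(A_0)\otimes\QQ$ is a totally definite quaternion algebra over $F$, and $\xi$ identifies $B^\times(\A_f^\ell)$ with $D^\times(\A_f^\ell)$. Being positive, the Rosati involution on $B$ is the canonical involution. Let $\mco_B=B\cap(\End(A_0)\otimes\ZZ_{(\ell)})$.

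Let $\Lambda$ be the universal deformation ring of $(A_0,\iota,\mu)$, taken modulo $\ell^s$ and modulo the $j$th power of its maximal ideal. Let $A$ be the resulting abelian scheme over $\Lambda$. For a form $h$ put
\[
\phi_h(b)=h(A,\iota,\mu,\xi b)\in\omega_A,\qquad b\in B^\times(\A_f^\ell)/U^\ell .
\]
This is the jet of $h$ at the point $xb$ of $X_U$. The map $h\mapsto\phi_h$ commutes with the untwisted Hecke operators.

The group $D^\times(\A_f^\ell)$ is transitive on the geometric connected components of the tower of Shimura varieties, by weak approximation for $F^\times$. As $X_U$ is smooth and proper, the points $xb$ therefore meet every component of its geometric special fibre. By smoothness, a section of $\omega/\ell^s$ that vanishes to infinite order at all these points is zero. The module of forms is finite, so $h\mapsto\phi_h$ is injective for large $j$. Fix such a $j$.

By Drinfeld's rigidity lemma \cite[\S1.1]{Ka}, there is an $a$ such that the elements of $\ell^a\mco_B$ lift to $\End(A)\otimes\ZZ_{(\ell)}$. Let $\gamma\in\Gamma=1+\ell^{a+s}\mco_B$. Then $\gamma$ lifts to an element of $1+\ell^s\End(A)\otimes\ZZ_{(\ell)}$. This lift is invertible and acts trivially on $\Lie A$. It commutes with $\iota$ and multiplies $\mu$ by the totally positive unit $\nrd\gamma$, since both statements can be checked on $A_0$. Hence $\phi_h(\gamma b)=\phi_h(b)$.

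Let $U'_\ell=1+\ell^{a+s}(\mco_B\otimes\ZZ_\ell)$, so that $B^\times\cap U'_\ell=\Gamma$. Then $\Gamma\backslash B^\times(\A_f^\ell)$ is one of the orbits of $B^\times(\A_f^\ell)$ on $B^\times\backslash B^\times(\A_f)/U'_\ell$. Extending $\phi_h$ by zero gives an equivariant embedding into $\mathcal S(U^\ell U'_\ell,\omega_A)$. The group $\omega_A$ is killed by $\ell^s$, so it embeds in a free $\ZZ/\ell^s$-module.

It remains to account for the twist in \ref{ch:katz}. The $\ZZ_\ell^\times$-valued character $b\mapsto|\nrd b|\,\mathrm N_{F/\QQ}(\nrd b_\ell)$ of $B^\times(\A_f)$ is trivial on $B^\times$, and it is trivial modulo $\ell^s$ on $U^\ell U'_\ell$. Multiplying by a suitable power of it gives the required embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:A}]
The algebra $B$ of Lemma \ref{le:jets} is ramified at $\fq$, and $U^\ell U'_\ell$ is maximal there. So Proposition \ref{pr:definite} applies to $N$.
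\end{proof}

\section{Hecke algebras for arithmetic three-manifolds}\label{se:betti}

\begin{chunk}\label{ch:betti}
Let $F$ be imaginary quadratic, $D$ a division algebra, and $\fd\fn$ squarefree. Let $\ell\ge7$ be unramified in $F$ and prime to $\fd\fn$. The isotropy groups of $Y=Y^D(\fn)$ then have order prime to $\ell$. In this section Hecke algebras have coefficients in $\mco$.

Let $\rhobar\colon G_F\to\GL_2(k)$ have determinant $\ve$, be finite flat at $\ell$, be unramified outside $\ell\fd\fn$, and be absolutely irreducible on $G_{F(\zeta_\ell)}$. Let $\fm$ be the corresponding maximal ideal, and let $\Sigma$ be the set of trivial primes dividing $\fd$. We assume that at every other prime $v\mid\fd\fn$ the representation $\rhobar$ is ramified and $\hh^0(F_v,\mathrm{ad}^0\rhobar(1))=0$.

A \emph{Taylor--Wiles set} $Q$ is a finite set of primes $v\nmid\fd\fn$ with $q_v\equiv1\pmod\ell$, for which $\rhobar(\Frob_v)$ has distinct eigenvalues in $k$, together with a choice of eigenvalue $\alpha_v$. Let $\Delta_Q$ be the maximal $\ell$-quotient of $\prod_{v\in Q}(\mco_F/v)^\times$. Let $Y_Q$ be the usual $\Delta_Q$-cover of the orbifold with additional $U_0(Q)$-level structure. Let $\TT_Q$ be the $\mco[\Delta_Q]$-algebra generated by the $T_v$ and the $U_v$, for $v\in Q$, acting on the localization of $\hh_1(Y_Q,\mco)$ at $\fm$ and the $U_v-\alpha_v$.

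Let $R^D_Q$ classify the deformations of $\rhobar$ that have determinant $\ve$, are finite flat at $\ell$, are unramified outside $\ell\fd\fn Q$, and are Steinberg at $\Sigma$. It is an $\mco[\Delta_Q]$-algebra through the action of inertia at $Q$. Put $R^D=R^D_\varnothing$.
\end{chunk}

\begin{conjG}
For all data as in \ref{ch:betti} and all Taylor--Wiles sets $Q$, there is a map of $\mco[\Delta_Q]$-algebras $R^D_Q\to\TT_Q$ that sends the trace of $\Frob_v$ to $T_v$ for $v\notin S\cup Q$.
\end{conjG}

\begin{proof}[Proof of Theorem \ref{th:C}]
We patch as in \cite{CG} and \cite[\S\S10, 11, 15]{IKM}. We recall the argument, since we assume a Galois action only on $\hh_1$. By the Krull--Schmidt theorem we may enlarge $\mco$, so that $k$ contains the eigenvalues of all elements in the image of $\rhobar$.

The local lifting rings at the primes $v\mid\ell\fd\fn$ outside $\Sigma$ are formally smooth. So there are Taylor--Wiles sets $Q_j$ of a fixed size, with $q_v\equiv1\pmod{\ell^j}$ for $v\in Q_j$, such that the framed version of $R^D_{Q_j}$ is a quotient of the ring $R_\infty$ of Proposition \ref{pr:unique}. Here $g$ is independent of $j$, and
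\[
\dim R_\infty=\dim S_\infty-1,
\]
where $S_\infty$ is the power series ring over $\mco$ in the diamond and framing variables.

The localized chain complex $P_j$ of $Y_{Q_j}$ is perfect over $\mco[\Delta_{Q_j}]$, and its derived coinvariants are the localized chain complex of $Y$. As $\fm$ is not Eisenstein, the latter has homology modulo $\varpi$ only in degrees $1$ and $2$. So a minimal model of $P_j$ has two terms, of ranks independent of $j$. Poincar\'e duality, composed with the Atkin--Lehner involutions at $Q_j$, gives an isomorphism of minimal complexes
\[
P_j\cong\Hom_{\mco[\Delta_{Q_j}]}\bigl(P_j,\mco[\Delta_{Q_j}]\bigr)[3]
\]
that commutes with the Hecke operators up to homotopy; see \cite[\S13]{IKM}. In particular the two ranks are equal.

Framing and patching along an ultrafilter give a self-dual complex $P_\infty=[S_\infty^a\to S_\infty^a]$. Its cokernel $M_\infty$ is an $R_\infty$-module on which $S_\infty$ acts through $R_\infty$. There is a surjection $R_\infty\to R^D$ that takes $r_v$ to a conjugate of $r|_{G_v}$ for $v\in\Sigma$, and
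\begin{equation}\label{eq:patch}
M_\infty\otimes_{R_\infty}R^D\cong\hh_1(Y,\mco)_\fm .
\end{equation}
Since $\dim R_\infty<\dim S_\infty$, the module $M_\infty$ is torsion over $S_\infty$. So $P_\infty$ is a resolution of it, and $M_\infty$ is maximal Cohen--Macaulay over $R_\infty$.

The self-duality of $P_\infty$ gives an isomorphism $M_\infty\cong\Ext^1_{S_\infty}(M_\infty,S_\infty)$. We check that it is $R_\infty$-linear. Given $x\in R_\infty$, choose for each $j$ a Hecke operator on the framed complex $P_j$ that induces $x$ on $\hh_1$. Patch these operators, together with the homotopies above. The result is an endomorphism of $P_\infty$ that lifts $x$ and commutes with the duality up to homotopy, as required. By local duality, $\Ext^1_{S_\infty}(M_\infty,S_\infty)$ and $\Hom_{R_\infty}(M_\infty,\omega)$ are both Matlis dual to the top local cohomology of $M_\infty$. So $M_\infty$ is self-dual.

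By hypothesis, some automorphic representation contributes to $\hh_1(Y,\overline\QQ_\ell)_\fm$. It is new at the primes dividing $\fn$, because $\rhobar$ is ramified there. By strong multiplicity one its eigenspace is a line, and the Hecke action in characteristic zero is semisimple. So by \eqref{eq:patch} some fibre of $M_\infty$ has dimension one. As $M_\infty$ is nonzero and torsion-free over the domain $R_\infty$, it has rank one. Proposition \ref{pr:unique} gives $M_\infty\cong C_\infty$, and the theorem follows from \eqref{eq:patch}.
\end{proof}

\begin{lemma}\label{le:L3}
Assume Conjecture G. In Case {\rm(PGL2)}, condition {\rm(L3)} holds for all but finitely many of the primes $\ell$ that satisfy {\rm(L1)} and {\rm(L2)}.
\end{lemma}

\begin{proof}
Write the conductor of $E_F$ as $\fd_0\fn_0$, where $\fd_0$ is a product of two primes, and let $D_0$ have discriminant $\fd_0$. By modularity, base change and the classical Jacquet--Langlands correspondence, $E$ contributes a line to the rational homology of $Y^{D_0}(\fn_0)$ in degree one. For large $\ell$ the integral homology has no $\ell$-torsion, and no other system of eigenvalues in it is congruent to that of $E$. Then $\hh_1(Y^{D_0}(\fn_0),\ZZ_\ell)_\fm\cong\ZZ_\ell$. Theorem \ref{th:C}, with $\Sigma$ empty, gives $R^{D_0}=\ZZ_\ell$. By (L2), the tangent space of this ring is $\hh^1_\varnothing(F,W)$.
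\end{proof}

\section{Applications to the Jacquet--Langlands correspondence}

It remains to raise the level on $\GL_2$ modulo $\ell^{2n}$. This step uses no conjecture.

\begin{chunk}\label{ch:raise}
Consider either weight one Hilbert modular forms or the first cohomology of Bianchi orbifolds, with coefficients in $\ZZ/\ell^{2n}$. For a prime $v$ not dividing the level, there are two pullbacks $\pi_1^*,\pi_2^*$ to level $U_0(v)$, and two traces $\pi_{1*},\pi_{2*}$ in the other direction. They satisfy
\[
\pi_{1*}\pi_1^*=\pi_{2*}\pi_2^*=1+q_v,\qquad\pi_{1*}\pi_2^*=T_v,\qquad\pi_{2*}\pi_1^*=S_v^{-1}T_v .
\]
The dual of the new quotient of homology is the common kernel of the traces at the primes dividing $\fd$. So an eigenvector of exact order $\ell^{2n}$ in this kernel gives a map $\TT^{\new}\to\ZZ/\ell^{2n}$.

Let $h$ be an eigenvector with eigenvalues $\lambda$, and let $v$ satisfy Proposition \ref{pr:primes}(2). Put $t=\lambda(T_v)=\alpha+\beta$ and $u=\lambda(S_v)=\alpha\beta/q_v$, and set
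\[
h^{(v)}=\pi_1^*h-\frac{t}{u(1+q_v)}\,\pi_2^*h .
\]
Then $\pi_{2*}h^{(v)}=0$, and
\[
\pi_{1*}h^{(v)}=\frac{(1+q_v)^2u-t^2}{u(1+q_v)}\,h=\frac{(\alpha-q_v\beta)(\beta-q_v\alpha)}{\alpha\beta(1+q_v)}\,h=0 .
\]
The operation $h\mapsto h^{(v)}$ commutes with Hecke operators and traces at other primes.
\end{chunk}

\begin{proof}[Proof of Theorem \ref{th:B}]
Take $\ell$ that satisfies (L1)--(L3) and is prime to the order of the narrow ray class group modulo $\fn$. Take $\Sigma=\{\fp,\fq\}$ from Proposition \ref{pr:primes}, and let $\fm$ be the kernel of $\lambda\bmod\ell$.

The form $f$ is the theta series of a cubic character of $F(\sqrt{-23})$. Its Fourier coefficients are integers, so it is a Katz form over $\ZZ_\ell$. By \ref{ch:raise}, the form $(f^{(\fp)})^{(\fq)}$ is killed modulo $\ell^{2n}$ by all four traces. Its Fourier coefficient at the unit ideal is $1$, so it has exact order $\ell^{2n}$. This proves (1).

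Deo, Dimitrov and Wiese \cite[Corollary in the Introduction]{DDW} prove that a non-Eisenstein localization of the Hecke algebra of parallel weight one Hilbert modular forms, with coefficients in $\QQ_\ell/\ZZ_\ell$ and level prime to $\ell$, has an attached Galois representation that is unramified at all primes not dividing the level. This includes the primes above $\ell$. We apply their theorem to $\TT_\fm$. The diamond operators factor through the narrow ray class group modulo $\fn$, whose order is prime to $\ell$. So the determinant of the representation is $\det\rho$. We obtain a surjection $R_\Sigma\to\TT_\fm$ that matches traces of Frobenius with the $T_v$.

By Proposition \ref{pr:primes} there is a $g\in R_\Sigma$ that kills $C(r|_{G_\fq})$ and has $\lambda(g)=\ell^n$. Let $N$ be as in (2). We may assume $N_\fm\ne0$. For each $s\ge1$, the module $N_s=N_\fm[\ell^s]$ lies in $M^D(U,\ZZ/\ell^s)_\fm$. The representation attached to $\TT(N_s)$ is the image of $r$, because the two have the same traces. So $g$ kills its module of coinvariants, and by Theorem \ref{th:A} the image of $g$ in $\TT(N_s)$ is zero. As $s$ is arbitrary, $g$ maps to zero in $\TT(N)_\fm$.

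Suppose that $\lambda\bmod\ell^{n+1}$ factors through $\TT(N)$. The composite
\[
R_\Sigma\longrightarrow\TT(N)_\fm\longrightarrow\ZZ/\ell^{n+1}
\]
agrees with $\lambda$ on traces, so it is $\lambda\bmod\ell^{n+1}$. It thus sends $g$ to $\ell^n\ne0$, a contradiction. This proves (2).

If $\TT^D_\fm=\TT^{\new}_\fm$, then (2) applies to $N=M^D_\fm$. This contradicts (1), since $n+1\le2n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:D}]
By \ref{ch:ell} and Lemma \ref{le:L3} we may assume (L1)--(L3). Take $\fq=q\mco_F$ from Proposition \ref{pr:primes}. The hypotheses of \ref{ch:betti} then hold for $\fd=\fp\fq$, with $\mco=\ZZ_\ell$ and $\Sigma=\{\fq\}$.

Let $h$ be a primitive eigenclass attached to $E_F$ in the first cohomology, with coefficients in $\ZZ_\ell$, of the Bianchi orbifold of level $\fp\fn$. It is killed by the traces at $\fp$, because it is new at $\fp$ and first cohomology groups are torsion-free. By \ref{ch:raise}, the class $h^{(\fq)}$ is killed modulo $\ell^{2n}$ by all four traces. Ihara's lemma for Bianchi groups \cite[\S4.1]{CV} says that $\pi_1^*\oplus\pi_2^*$ is injective on first cohomology with coefficients in $\FF_\ell$, localized at $\fm$. So $h^{(\fq)}$ has exact order $\ell^{2n}$, and $\lambda\bmod\ell^{2n}$ factors through $\TT^{\new}$. By Proposition \ref{pr:primes}(1), $E[\ell^{2n}]$ is Steinberg at $\fq$. It satisfies the other conditions that define $R^D$, so it is a point of $R^D$. This proves (1).

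By the choice of $q$ we have $a_q(E)\equiv0\equiv q+1\pmod\ell$. Ribet's level raising theorem \cite{Ri1} gives a weight two newform over $\QQ$, with trivial character, that is congruent to $E$ and new at $q$. Its level is exactly $q$ times the conductor of $E$, as $\rhobar$ is ramified at the primes of bad reduction. Its base change to $F$ transfers to $D$. So $H=\hh_1(Y^D(\fn),\ZZ_\ell)_\fm$ has positive rank, and Theorem \ref{th:C} gives
\[
H\cong C(r|_{G_\fq})\otimes_{R_{\{\fq\}}}R^D,\qquad\TT^D_\fm=R^D/\ann H,
\]
where $r$ is universal over $R_{\{\fq\}}$.

Consider the image of $\ann H$ under the map $R^D\to\ZZ/\ell^{2n}$ given by $E[\ell^{2n}]$. It contains $\ell^n$, by Proposition \ref{pr:primes}(1). It kills $H\otimes_{R^D}\ZZ/\ell^{2n}\cong(\ZZ/\ell^n)^2$, so it equals $(\ell^n)$. In particular $\ann H\ne0$. A map out of $R^D$ is determined by its values on traces, so $\lambda\bmod\ell^s$ factors through $\TT^D$ if and only if $s\le n$. This proves (2), and completes the proof.
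\end{proof}

\begin{thebibliography}{IKM2}

\bibitem[BE]{BE} D. A. Buchsbaum and D. Eisenbud, \emph{What annihilates a module?}, J. Algebra 47 (1977).

\bibitem[CG]{CG} F. Calegari and D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).

\bibitem[CM]{CM} F. Calegari and B. Mazur, \emph{Nearly ordinary Galois deformations over arbitrary number fields}, J. Inst. Math. Jussieu 8 (2009).

\bibitem[CV]{CV} F. Calegari and A. Venkatesh, \emph{A torsion Jacquet--Langlands correspondence}, Ast\'erisque 409 (2019). Section numbers refer to arXiv:1212.3847.

\bibitem[Ca1]{Ca1} H. Carayol, \emph{Sur la mauvaise r\'eduction des courbes de Shimura}, Compositio Math. 59 (1986).

\bibitem[Ca2]{Ca2} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem[Ca3]{Ca3} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).

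\bibitem[DDT]{DDT} H. Darmon, F. Diamond and R. Taylor, \emph{Fermat's Last Theorem}, in Elliptic curves, modular forms and Fermat's last theorem, International Press, 1997.

\bibitem[DDW]{DDW} S. V. Deo, M. Dimitrov and G. Wiese, \emph{Unramifiedness of weight $1$ Hilbert Hecke algebras}, Algebra Number Theory 18 (2024); arXiv:1911.11196.

\bibitem[Ei]{Ei} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Springer, 1995.

\bibitem[He]{He} D. Helm, \emph{On maps between modular Jacobians and Jacobians of Shimura curves}, Israel J. Math. 160 (2007).

\bibitem[IKM]{IKM} S. B. Iyengar, C. B. Khare and J. Manning, \emph{Congruence modules and the Wiles--Lenstra--Diamond numerical criterion in higher codimensions}, Invent. Math. 238 (2024); arXiv:2206.08212.

\bibitem[IKM2]{IKM2} S. B. Iyengar, C. B. Khare and J. Manning, \emph{The commutative algebra of congruence ideals and applications to number theory}, arXiv:2510.05418.

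\bibitem[Ja]{Ja} F. Jarvis, \emph{Mazur's principle for totally real fields of odd degree}, Compositio Math. 116 (1999).

\bibitem[Ka]{Ka} N. M. Katz, \emph{Serre--Tate local moduli}, in Surfaces alg\'ebriques, Lecture Notes in Math. 868, Springer, 1981.

\bibitem[Ko]{Ko} R. E. Kottwitz, \emph{Points on some Shimura varieties over finite fields}, J. Amer. Math. Soc. 5 (1992).

\bibitem[Ma]{Ma} J. Manning, \emph{Patching and multiplicity $2^k$ for Shimura curves}, Algebra Number Theory 15 (2021).

\bibitem[Ne]{Ne} J. Newton, \emph{Completed cohomology of Shimura curves and a $p$-adic Jacquet--Langlands correspondence}, Math. Ann. 355 (2013).

\bibitem[Ra]{Ra} R. Ramakrishna, \emph{Deforming Galois representations and the conjectures of Serre and Fontaine--Mazur}, Ann. of Math. 156 (2002).

\bibitem[Ri1]{Ri1} K. A. Ribet, \emph{Raising the levels of modular representations}, in S\'eminaire de Th\'eorie des Nombres, Paris 1987--88, Birkh\"auser, 1990.

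\bibitem[Ri2]{Ri2} K. A. Ribet, \emph{Multiplicities of Galois representations in Jacobians of Shimura curves}, Israel Math. Conf. Proc. 3 (1990).

\bibitem[Se]{Se} J.-P. Serre, \emph{Two letters on quaternions and modular forms (mod $p$)}, Israel J. Math. 95 (1996).

\bibitem[Sh]{Sh} J. Shotton, \emph{Local deformation rings for $\GL_2$ and a Breuil--M\'ezard conjecture when $\ell\ne p$}, Algebra Number Theory 10 (2016).

\end{thebibliography}

\end{document}
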